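\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Parabolic towers and wandering intervals]{Parabolic Towers and Wandering Intervals of Circle Maps with an Asymmetric Critical Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide when Denjoy's theorem holds for circle homeomorphisms with one singular point, of orders $1\le a<b$ on its two sides. If $a>1$, there are no wandering intervals. If $a=1$, there may be: the map $x\mapsto x^2+\tau \pmod 1$ has one for uncountably many $\tau$. The examples are limits of towers of parabolic renormalizations.
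\end{abstract}
\maketitle

\section{Introduction}

Denjoy \cite{D} proved that a $C^2$ circle diffeomorphism without periodic points is conjugate to a rotation. Equivalently, it has no \emph{wandering interval}, that is, no nondegenerate interval with pairwise disjoint iterates. His argument allows finitely many jumps of $\log f'$ (see \cite{He}). Yoccoz \cite{Yo} extended the theorem to maps with non-flat critical points, and the renormalization theory of critical circle maps starts from this extension.

Yoccoz's proof needs each critical point to have the same order on both sides. This paper is about what happens otherwise. We say that an orientation preserving homeomorphism $f$ of $\mathbf T=\R/\Z$ has \emph{orders} $(a,b)$ if it is $C^2$ with $f'>0$ away from $0$, and
$$f'(-x)=c_-x^{a-1}(1+O(x^\kappa)),\qquad f'(x)=c_+x^{b-1}(1+O(x^\kappa))\qquad (x\downarrow0)$$
for some $c_\pm,\kappa>0$. It is of \emph{power-law type} if moreover
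$$f(0)-f(-x)=\psi_-(x)^a,\qquad f(x)-f(0)=\psi_+(x)^b$$
for small $x\ge0$, where $\psi_\pm$ are $C^2$ up to $0$ and $\psi_\pm'(0)>0$. It is \emph{convex} if its lift is convex on $[0,1]$. For $0<a\le1<b$, the map $1-(1-x^b)^a$ has all of these properties.

Can a map of power-law type with $1\le a<b$ and without periodic points have a wandering interval? The question is discussed by van Strien \cite{vS} and by Kozlovski and van Strien \cite{KvS}. For asymmetric unimodal maps, wandering intervals were ruled out in a period-doubling case in \cite{KvS}, and then by Olivares-Vinales and Shen \cite{OS}. On the circle, Hall \cite{Ha} constructed a $C^\infty$ map with a wandering interval, and Palmisano \cite{P} constructed one with a half-critical point. Both constructions depend on the critical points being flat. To our knowledge the case of finite, unequal orders has remained open.

We show that the answer depends on whether $a=1$. The simplest counterexample is a quadratic polynomial.

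\medskip\noindent
{\bf Theorem A.} {\sl Let $0<d^2<c<d<1$. There are uncountably many $\tau$, arbitrarily close to $0$, for which the circle homeomorphism
$$x\mapsto x^2+\tau \pmod 1,\qquad 0\le x<1,$$
has an irrational rotation number and $[c,d]$ is a wandering interval.}

\medskip\noindent
The same happens in every convex family. Call $\tau$ an \emph{irrational parameter} if $f_\tau=f+\tau$ has an irrational rotation number.

\medskip\noindent
{\bf Theorem B.} {\sl Let $f$ be convex, with orders $0<a\le1<b$. Every neighborhood of an irrational parameter contains a Cantor set of irrational parameters for which $f_\tau$ has a wandering interval. If $a=1$, then $f_\tau$ is nevertheless conjugate to a rotation for a residual subset of the irrational parameters.}

\medskip\noindent
When the derivative vanishes on both sides, Yoccoz's theorem survives.

\medskip\noindent
{\bf Theorem C.} {\sl A map of power-law type with orders $a,b>1$ and without periodic points is conjugate to a rotation.}

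\medskip\noindent
Together these results answer the question.

\medskip\noindent
{\bf Theorem D.} {\sl Let $1\le a<b$. There is a map of power-law type with orders $(a,b)$, with no periodic points and with a wandering interval, if and only if $a=1$.}

\medskip
The method comes from Yampolsky's paper \cite{Ya}. He treats unbounded rotation numbers by letting partial quotients become infinite. Renormalization then turns into parabolic renormalization, which is read on the \'Ecalle cylinders of a parabolic orbit (see also \cite{Do}), and sequences of renormalizations turn into towers with parabolic levels. His towers are rigid, so parabolic renormalization forgets the map one starts from.

We use towers all of whose levels are parabolic. When $a\le1<b$, the singular point can itself play the role of the parabolic point, since it attracts on one side and repels on the other. We find the opposite of rigidity: in the limit, parabolic renormalization \emph{preserves} the \'Ecalle coordinate (Theorem \ref{cons}). An interval that fits in a fundamental domain at one level can therefore be kept inside one at all levels. Protecting an interval through successive perturbations is Hall's idea; here the conservation law replaces flatness.

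The proof of Theorem C follows the same quantities. When a wandering interval $[\eps,R]$ returns closer to $0$ on the side of higher order, $\log(R/\eps)$ is multiplied by at least $b$, while $\log(1/R)$ is multiplied by at most $b/a$. These two rates are incompatible when $a>1$.

Our examples have Liouville rotation numbers. We do not determine which rotation numbers can occur, and we do not treat maps with several singular points.

\section{Preliminaries}

\noindent{\bf Notation.}
We write $X\lesssim Y$ for $X\le CY$, and $X\asymp Y$ if also $Y\lesssim X$. The constant $C$ may change from line to line. Points near $0\in\mathbf T$ are identified with real numbers. In the family $f_\tau$ we use the lift with $f(0)=0$. The rotation number $\rho(\tau)$ is continuous and non-decreasing, and takes each irrational value exactly once \cite[\S11.1]{KH}.

\medskip\noindent{\bf Rotations.}
For an irrational $\rho$, let $\br n\in(-\frac12,\frac12)$ represent $n\rho$ mod $1$. A \emph{level} is a triple $v<u<w$ of denominators of consecutive convergents of $\rho$, with $\br u>0$. Then $\br v,\br w<0$ and, for some $m\ge1$,
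$$w=v+mu,\qquad |\br v|=m\br u+|\br w|,\qquad |\br w|<\br u .$$
We recall three standard facts, valid at all high levels (see \cite[Ch.~I]{MvS}).
\begin{itemize}
\item[(R1)] Any $u$ consecutive points of an orbit of the rotation are $|\br v|$-separated, and any $w$ consecutive points are $\br u$-separated. Hence, if $0<n<w$ and $0<\br n<|\br v|$, then $n=iu$ and $\br n=i\br u$ for some $i$.
\item[(R2)] The times $j$ at which $\br j$ is negative and closer to $0$ than every earlier negative value are the numbers $v+iu$, $1\le i\le m$, taken over all levels.
\item[(R3)] Let $t=v+iu$ with $0\le i<m$, so that $|\br t|>\br u$. Among consecutive orbit points $\theta_0,\dots,\theta_{u+t-1}$, the left neighbor of $\theta_k$ is $\theta_{k-u}$ if $k\ge u$, and $\theta_{k+t}$ otherwise. The right neighbor is $\theta_{k+u}$ if $k<t$, and $\theta_{k-t}$ otherwise.
\end{itemize}

\medskip\noindent{\bf Cross-ratios.}
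A \emph{triple} is an arc $\mathcal T=A\cup K\cup B$ divided into three consecutive arcs, listed from left to right. Put
$$H(\mathcal T)=\log\Big(1+\frac{|K|}{|A|}\Big)+\log\Big(1+\frac{|K|}{|B|}\Big).$$
We call the summands the \emph{left term} and the \emph{right term}. Maps with negative Schwarzian derivative do not decrease $H$.

In the next two lemmas, $f$ is of power-law type with $1<a\le b$, and $W'\Subset W$ are small fixed neighborhoods of $0$.

\begin{lem}\label{cr}
Suppose that $\mathcal T$ lies in $W$ or avoids $W'$, and that $0\notin K\cup\operatorname{int}A$. Then $H(f\mathcal T)\ge H(\mathcal T)-C|K|$ if $0\notin\operatorname{int}B$, and $H(f\mathcal T)\ge H(\mathcal T)-C$ otherwise.
\end{lem}

\begin{proof}
If $\log g'$ is Lipschitz, the averages of $g'$ over $A$ and over $A\cup K$ have ratio $1+O(|K|)$, and similarly for $B$. So $g$ changes $H$ by $O(|K|)$. This applies to $f$ off $W'$ and to $\psi_\pm$. Powers with exponent greater than $1$ have negative Schwarzian derivative, and the first claim follows.

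Now let $0\in\operatorname{int}B$, and let $-l$ and $-n$ be the left ends of $A$ and $K$. We have $|f(A\cup K)|\asymp l^{a-1}|A\cup K|$ and $|fA|\lesssim l^{a-1}|A|$, so the left term drops by at most $C$. If $|B|\ge|K|$, the right term is at most $\log2$ to begin with. If $|B|<|K|$, then $b\ge a$ gives $|fB|\lesssim|B|^a\le n^{a-1}|B|$, while $|f(K\cup B)|\gtrsim n^a\gtrsim n^{a-1}|K\cup B|$. So the right term also drops by at most $C$.
\end{proof}

No such estimate holds when $0\in\operatorname{int}A$. In that case we use the following.

\begin{lem}\label{bad}
Let $\mathcal T=[-y,\eps)\cup[\eps,R]\cup B\subset W$ with $y,\eps>0$, and suppose $H(f\mathcal T)\le C_0$. Then $|B|\gtrsim R-\eps$. If $\eps/R$ is small enough, then also $R^b\lesssim y^a$. The constants and the threshold depend only on $f$ and $C_0$.
\end{lem}

\begin{proof}
Let $K=[\eps,R]$. We have $R^{b-1}|K|\asymp|fK|\lesssim\min(|fA|,|fB|)$. If $|B|\le R$, then $|fB|\lesssim R^{b-1}|B|$, and this gives the first claim. The second follows from $|fA|\lesssim y^a+\eps^b$.
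\end{proof}

\section{Singular parabolic orbits and their perturbations}

In this section and the next, $f$ is convex with orders $0<a\le1<b$. We put $\beta=\log b$ and $\alpha=\log(1/a)$.

\medskip\noindent{\bf Parabolic parameters.}
For each reduced fraction $p/q$ there is exactly one $\tau$ with $f_\tau^q(0)=p$. We call it \emph{parabolic}. Fix such a $\tau$, and put $F=f_\tau^q-p$. Let $O\subset\R$ be the lift of the periodic orbit of $0$. The components of $\R\setminus O$ are called \emph{atoms}, and those adjacent to $0$ are denoted $(z_-,0)$ and $(0,z_+)$.

\begin{lem}\label{semi}
We have $F(x)<x$ for $x\notin O$. If $a=1$, then $M=F'(0-)>1$.
\end{lem}

\begin{proof}
The map $f_\tau$ permutes the atoms and is convex on each of them. So $F$ is convex on each atom and fixes its ends. Since $b>1$, the derivative of $F$ vanishes at the left end. Both claims follow.
\end{proof}

This is our only use of convexity. Near $0$ we have $F=\Phi\circ f$, where $\Phi$ is a local $C^2$ diffeomorphism fixing $0$. Define
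$$T(x)=\lim_{n\to\infty}b^{-n}\log\frac1{F^n(x)},\qquad x\in(0,z_+).$$
In the coordinate $t=\log(1/x)$, the map $F$ has the form $bt+O(1)$, and its derivative tends to $b$ exponentially fast as $t\to\infty$. Hence the limit exists in $C^1$ on compact sets, $T$ is a decreasing homeomorphism onto $(0,\infty)$, and $T\circ F=bT$. Likewise, if $a<1$,
$$U(x)=\lim_{n\to\infty}a^{n}\log\frac1{|F^{-n}(x)|},\qquad x\in(z_-,0),$$
is an increasing homeomorphism onto $(0,\infty)$, and $U\circ F=aU$.

For $x\notin O$, let $x^+$ and $x^-$ be the first points of the forward orbit of $x$, taken mod $1$, in $(0,z_+)$ and in $(z_-,0)$. The \emph{incoming phase} of $x$ is $s(x)=\log T(x^+)$. If $a<1$, its \emph{outgoing phase} is $\sigma(x)=\log U(x^-)$. Both are homeomorphisms from each atom onto $\R$. Two points lie on the same full orbit in $\mathbf T$ exactly when their incoming phases agree mod $\beta$. Thus $\R/\beta\Z$ takes the place of the equator of the \'Ecalle cylinder.

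\medskip\noindent{\bf Opening the gate.}
Choose $1\le k\le q$ and $p'$ with $kp-p'q=1$. Then $G=f_\tau^k-p'$ sends each point of $O$ to the next one, so it maps $(z_-,0)$ onto $(0,z_+)$. For small $\eps>0$, put
$$F_\eps=f_{\tau-\eps}^q-p,\quad G_\eps=f_{\tau-\eps}^k-p',\quad L=-F_\eps(0)>0,\quad\lambda=\log(1/L).$$
The maps $F_\eps$ and $G_\eps$ commute, and $F_\eps<\operatorname{id}$ everywhere. From now on constants may depend on $\tau$ but not on $\eps$, and $o(1)$ refers to $\eps\to0$.

Near $0$ we have $F_\eps=-L+\Phi_\eps\circ f$, where $\Phi_\eps(0)=0$ and $\Phi_\eps\to\Phi$ in $C^1$. So there is a small $\delta>0$ such that
\begin{equation}\label{loc}
\begin{aligned}
F_\eps(x)+L&\asymp x^b,& F_\eps'(x)&\asymp x^{b-1}&&(0<x\le2\delta),\\
-F_\eps(x)-L&\asymp|x|^a,& F_\eps'(x)&\asymp|x|^{a-1}&&(-2\delta\le x<0).
\end{aligned}
\end{equation}
If $a=1$, then moreover $F_\eps'(x)\to M$ as $x\uparrow0$ and $\eps\to0$.

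\begin{lem}\label{casc}
The following hold uniformly for $x$ in a compact subset of $(0,z_+)$.
\begin{itemize}
\item[(i)] If $\eps\to0$ and $n\to\infty$ with $F_\eps^n(x)\ge L$, then $b^{-n}\log(1/F_\eps^n(x))-T(x)\to0$.
\item[(ii)] Given $\eta>0$, for small $\eps$ the inequality $b^nT(x)\le(1-\eta)\lambda$, $n\ge0$, implies $F_\eps^n(x)\ge L$.
\end{itemize}
\end{lem}

\begin{proof}
Write $x_i=F_\eps^i(x)$. If $x_i\le\delta$ and $x_{i+1}\ge L$, then (\ref{loc}) gives $\log(1/x_{i+1})=b\log(1/x_i)+O(1)$. So, for large fixed $n_0$, the quantity $b^{-n}\log(1/x_n)$ changes by $O(b^{-n_0})$ after time $n_0$. At time $n_0$ it is close to $T(x)$ when $\eps$ is small. This proves (i).

For (ii), let $n$ be the first time with $x_n<L$. Then $n\to\infty$ as $\eps\to0$, and $x_{n-1}^b\lesssim L$. By (i), $b^nT(x)\ge(1-o(1))\lambda$.
\end{proof}

\medskip\noindent{\bf Parabolic renormalization.}
The number $G_\eps F_\eps^N(0)$ is strictly decreasing in $\eps$ and equals $z_+$ at $\eps=0$. For fixed $\eps>0$ it tends to $-\infty$ as $N\to\infty$. So it vanishes at a unique $\eps_N>0$, and $\eps_N\to0$. The parameter $\tau_N=\tau-\eps_N$ is parabolic, with the reduced rotation number $(Np+p')/(Nq+k)$.

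From now on $\eps=\eps_N$. The objects attached to $\tau_N$ carry a hat. In particular $\hat F=G_\eps\circ F_\eps^N$, and the passage from $F$ to $\hat F$ is our version of parabolic renormalization.

Put $y_n=F_\eps^n(0)$, so that $y_1=-L$. Let $i=i(N)$ be the least index with $y_i\le-\delta$. The point $y_i$ stays in a compact subset of $(z_-,0)$. We say that a sequence of $N$'s \emph{converges} if $y_i$ tends to some $y_*$ along it. The full $f_\tau$-orbit of $y_*$ is then called the \emph{limit orbit}. Each of its points is a limit of points of $\hat O$. Every sequence has a convergent subsequence.

\begin{lem}\label{phase}
Along a convergent sequence,
\begin{align}
\lambda&=b^{N-i}\,T(Gy_*)\,(1+o(1)),\label{in}\\
\lambda&=a^{1-i}\,U(y_*)\,(1+o(1))\quad\text{if }a<1,\label{out}\\
\lambda&=N\log M\,(1+o(1))\quad\text{if }a=1.\label{lin}
\end{align}
In particular, $\log\lambda\to s(y_*)$ mod $\beta$.
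\end{lem}

\begin{proof}
Put $w_n=F_\eps^nG_\eps(y_i)$ and $j=N-i$. Then $w_0\to Gy_*$ and $w_j=0$, so $j\to\infty$. By (\ref{loc}), $w_{j-1}\asymp L^{1/b}$. Now Lemma \ref{casc}(i) gives (\ref{in}), and shows that $j=O(\log\lambda)$.

Let $a<1$, and put $t_n=\log(1/|y_n|)$. For $1\le n<i$ we have $L\le|y_n|\le|y_n|^a$, so $t_{n+1}=at_n+O(1)$. Hence $|a^{i-1}\lambda-a^dt_{i-d}|\lesssim a^d$ for $0\le d<i$. For fixed $d$ we have $y_{i-d}\to F^{-d}(y_*)$. Letting $d\to\infty$ gives (\ref{out}).

Let $a=1$. Given $\eta>0$, all but boundedly many of the steps $y_n\mapsto y_{n+1}$, $n<i$, take place where $|F_\eps'-M|<\eta$. Since $M>1$, we obtain
\begin{equation}\label{geo}
|y_n|=L\,M^nL^{o(1)}\qquad\text{uniformly for }1\le n\le i .
\end{equation}
So $i\log M=\lambda(1+o(1))$, and (\ref{lin}) follows.
\end{proof}

The next lemma is the main estimate. It says that the expansion on the way out of the gate cancels the contraction on the way in.

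\begin{lem}\label{new}
Fix $\eta>0$. Uniformly for $0<x\le L^{(1+\eta)/b}$, we have $\hat F(x)=x^bL^{o(1)}$. For large $N$ these points lie in $(0,\hat z_+)$, and
$$\hat T(x)=\log(1/x)+o(\lambda).$$
\end{lem}

\begin{proof}
By (\ref{loc}), $F_\eps(x)=y_1+d$ with $d\asymp x^b\le L^{1+\eta}$. Follow the points $y_1$ and $y_1+d$ through the rest of the composition $\hat F=F_\eps^j\circ G_\eps\circ F_\eps^i$. The first of them visits
$$y_1,\dots,y_i,\ w_0,\dots,w_{j-1},\ 0 .$$
Before the last step, let $r$ be the distance between the two points divided by the modulus of the first. Initially $r=d/L\lesssim L^\eta$. As long as $r$ is small, it changes as follows.

A step $w_n\mapsto w_{n+1}$ with $n<j-1$ multiplies $r$ by a factor $\asymp1$. For $w_n\le\delta$ this follows from (\ref{loc}) and $w_{n+1}\ge L$. For $w_n>\delta$, and for the step $G_\eps$, it follows by compactness. If $a<1$, the same holds for the steps $y_n\mapsto y_{n+1}$. There are $O(\log\lambda)$ steps of these kinds, so any run of them changes $r$ by a factor $\lambda^{O(1)}=L^{o(1)}$.

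If $a=1$, the first $n-1$ steps, $n\le i$, multiply the distance by $M^nL^{o(1)}$, for the same reason as in (\ref{geo}). By (\ref{geo}), they change $r$ by a factor $L^{o(1)}$.

By induction, $r=(d/L)L^{o(1)}$ throughout, so $r$ does stay small. After the last step the distance is $\asymp w_{j-1}^b\,r\asymp Lr=d\,L^{o(1)}$. This proves the first claim.

It follows that $\hat F(x)<x$ on the whole interval $(0,L^{(1+\eta)/b}]$. So this interval contains no point of $\hat O$, and is invariant under $\hat F$. Summing the relations $\log(1/\hat F(x))=b\log(1/x)+o(\lambda)$ along an orbit gives the formula for $\hat T$.
\end{proof}

\section{Towers}

\noindent{\bf Conservation of the phase.}

\begin{thm}\label{cons}
Let $J$ be a compact interval disjoint from $O$. Consider a convergent sequence of $N$'s whose limit orbit misses $J$. Then $J\cap\hat O=\emptyset$ for large $N$, and the oscillation of $\hat s-s$ on $J$ tends to $0$. If $a<1$, so does the oscillation of $\hat\sigma-\sigma$.
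\end{thm}

\begin{proof}
There is an iterate $f_\tau^m$ which sends each $x\in J$ to $x^+$ mod $1$. Let $x_\eps\in(0,z_+)$ be the corresponding image under $f_{\tau-\eps}^m$. Then $\log T(x_\eps)=s(x)+o(1)$ uniformly on $J$.

By hypothesis $s(y_*)\notin s(J)+\beta\Z$, and by Lemma \ref{phase}, $\log\lambda\to s(y_*)$ mod $\beta$. So there are $\eta>0$ and integers $n=n(N)\to\infty$ such that
$$e^{\eta}\lambda/b\le b^nT(x_\eps)\le e^{-\eta}\lambda\qquad\text{for all }x\in J .$$
By Lemma \ref{casc}, the point $x'=F_\eps^n(x_\eps)$ is positive and $\log(1/x')=b^nT(x_\eps)(1+o(1))$. In particular $x'\le L^{(1+\eta/2)/b}$. Lemma \ref{new} now shows that $x'\in(0,\hat z_+)$ and
$$\log\hat T(x')=s(x)+n\beta+o(1).$$
The map $x\mapsto x'$ is an iterate of $f_{\tau_N}$ mod $1$. So $J\cap\hat O=\emptyset$, and $\log\hat T(x')-\hat s(x)$ is constant on $J$. This proves the claims about $\hat O$ and $\hat s$.

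For $a<1$ we reverse time. The map $\check f(x)=-f^{-1}(-x)$ is convex and has orders $(1/b,1/a)$. For every parameter $\tau'$, the reflection $x\mapsto\tau'-x$ conjugates $f_{\tau'}^{-1}$ to $\check f_{\tau'}$ and sends $f_{\tau'}(0)$ to $0$. So the two families have the same parabolic parameters, with the same rotation numbers. At each of these, $\check T(-f(x))=aU(x)$ for $x\in(z_-,0)$. Hence, on every atom, the reflection turns $\sigma$ into the incoming phase of $\check f$, up to an additive constant.

Enlarge $J$ slightly to an interval $J'$ which still satisfies the hypotheses. Since $\hat O$ misses $J'$, no limit orbit of $\check f$ along our sequence meets the interior of $\tau-J'$. Apply the part already proved to $\check f$ and to an interval lying strictly between $\tau-J$ and $\tau-J'$. This interval contains $\tau_N-J$ for large $N$, and the claim about $\hat\sigma$ follows.
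\end{proof}

\medskip\noindent{\bf Choosing the next level.}

\begin{defn}
A compact interval $J$ is \emph{thin} at a parabolic parameter if $J\cap O=\emptyset$ and
$$|s(J)|<\beta\quad(a=1),\qquad\quad|s(J)|+|\sigma(J)|<\min(\alpha,\beta)\quad(a<1).$$
\end{defn}

\begin{lem}\label{next}
If $a=1$, every orbit of $f_\tau$ off $O$ is a limit orbit. For all $a\le1$, an interval which is thin at $\tau$ is thin at $\tau_N$ for infinitely many $N$.
\end{lem}

\begin{proof}
If $a=1$, then $\log\lambda=\log N+\log\log M+o(1)$ by (\ref{lin}). This sequence accumulates at every point of $\R/\beta\Z$, which proves the first claim.

Let $J$ be thin. By Theorem \ref{cons}, it is enough to find a limit orbit which misses $J$. For $a=1$ there is one, since $|s(J)|<\beta$.

Let $a<1$, and suppose that all limit orbits meet $J$. Then they all meet $J^-=\{x^-:x\in J\}$. Take a sequence along which both $N$ and $N+1$ converge, with data $(i,y_*)$ and $(i',y_*')$. Formulas (\ref{in}) and (\ref{out}) remain true when $(i,y_*)$ is replaced by $(i+d,F^dy_*)$. So we may assume that $y_*,y_*'\in J^-$. With $\Theta=\log T\circ G-\log U$, these formulas give
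$$\Theta(y_*)=(i-1)\alpha-(N-i)\beta+o(1).$$
Subtracting this from the same relation for $N+1$, we get
$$\Theta(y_*')-\Theta(y_*)=(i'-i)(\alpha+\beta)-\beta+o(1).$$
For every integer $d$ we have $|d(\alpha+\beta)-\beta|\ge\min(\alpha,\beta)$. But the oscillation of $\Theta$ on $J^-$ is at most $|s(J)|+|\sigma(J)|<\min(\alpha,\beta)$. This is a contradiction.
\end{proof}

\medskip\noindent{\bf Infinite towers.}
A \emph{tower} is a sequence of parabolic parameters $\tau^0>\tau^1>\cdots$, each of which is one of the perturbations $\tau_N$ of the preceding one.

\begin{thm}\label{tower}
Let $J$ be thin at a parabolic parameter $\tau^0$. Every neighborhood of $\tau^0$ contains a Cantor set of irrational parameters for which $J$ is a wandering interval.
\end{thm}

\begin{proof}
Choose a thin interval $J'$ with $J$ in its interior. We build a tower at all of whose levels $J'$ is thin.

Suppose $\tau^n$ has been chosen, with rotation number $p_n/q_n$. By Lemma \ref{semi}, the rotation number is less than $p_n/q_n$ to the left of $\tau^n$. Choose $\delta_n<2^{-n}$ so small that
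\begin{equation}\label{liou}
0<p_n/q_n-\rho(\tau)<q_n^{-n}\qquad\text{for }\tau\in\Delta_n=(\tau^n-\delta_n,\tau^n).
\end{equation}
We also require $\overline{\Delta_n}\subset\Delta_{n-1}$, or, for $n=0$, that $\overline{\Delta_0}$ lie in the given neighborhood. Lemma \ref{next} offers infinitely many choices of $\tau^{n+1}\in\Delta_n$. Keep two of them at every step, with disjoint intervals $\overline{\Delta_{n+1}}$. The limits of the resulting towers form a Cantor set.

Let $\tau=\lim\tau^n$ be one of these limits. Since $q_n\to\infty$, (\ref{liou}) shows that $\rho(\tau)$ is a Liouville number. The orbit of $0$ under $f_{\tau^n}$ misses $J'$ for every $n$. So its orbit under $f_\tau$ misses the interior of $J'$. The closure of that orbit contains the minimal set of $f_\tau$. Hence $J$ lies in a gap of the minimal set, and is wandering.
\end{proof}

\section{Closest returns of a wandering interval}

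In this section $f$ is of power-law type, with $1<a\le b$ and an irrational rotation number $\rho$. Let $\pi$ be the monotone semiconjugacy to the rotation with $\pi(0)=0$. We assume that $\pi^{-1}(0)=\{0\}$ and that some fiber $J$ of $\pi$ is a nondegenerate interval.

Put $J_k=f^k(J)$, $\theta_k=\pi(J_k)$ and $x_k=f^k(0)$. The \emph{rotation length} of an arc is the length of its image under $\pi$. Every arc of small rotation length lies in $W$ or avoids $W'$. Since $\sum|J_k|\le1$, Lemma \ref{cr} gives the following.

\smallskip\noindent
$(*)$ \emph{Let $\mathcal T$ be a triple of small rotation length with middle arc $J_k$. Suppose that, among $\mathcal T,\dots,f^{n-1}\mathcal T$, none has $0$ inside its left arc and at most four have $0$ inside their right arc. Then $H(f^n\mathcal T)\ge H(\mathcal T)-C$.}
\smallskip

When $J_k$ is near $0$ and to its right, write $J_k=[\eps_k,R_k]$ and $\Lambda_k=\log(R_k/\eps_k)$. A time $r\ge0$ is a \emph{return} if $\theta_r$ is the first point to the right of $0$ among $\theta_0,\dots,\theta_r$.

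We begin with the shortest interval argument of Yoccoz \cite{Yo}. In the symmetric case it ends the proof. Here it only locates the place where cross-ratio is lost.

\begin{lem}\label{short}
Let $(v,u,w)$ be a high level, let $t\in\{v,w-u\}$, and let $r$ be the last return before time $u+t$. There is a triple $[-L,\eps_r)\cup J_r\cup B$ with $L>0$, whose side arcs have rotation length at most $|\br t|$, such that
$$|B|\gtrsim|J_r|,\qquad R_r^b\lesssim L^a .$$
Moreover, $\Lambda_r\to\infty$ as the level tends to infinity.
\end{lem}

\begin{proof}
Let $J_k$ be the shortest of $J_0,\dots,J_{u+t-1}$. Let $\mathcal T_k$ be the triple with middle arc $J_k$ which ends at the far ends of its two neighbors in this family. Then $H(\mathcal T_k)\le\log4$. Put $\mathcal T_i=f^{i-k}\mathcal T_k$ for $0\le i\le k$.

By (R3), the left arc of $\mathcal T_i$ projects into the arc between $\theta_i$ and its left neighbor. So it can contain $0$ only if $i=r$. The right arcs have rotation length at most $|\br t|$. Since $u+v\le2u$ and $|\br{w-u}|<2\br u$, (R1) shows that at most four of them contain $0$.

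As the level grows, $\mathcal T_0$ shrinks to $J$, and so $H(\mathcal T_0)\to\infty$. By $(*)$, we must have $r<k$, and $0$ must lie inside the left arc of $\mathcal T_r$. Applying $(*)$ before and after time $r$, we find that $H(\mathcal T_r)\to\infty$ and $H(f\mathcal T_r)\le C$.

By Lemma \ref{bad}, the right term of $H(\mathcal T_r)$ is bounded. So the left term tends to infinity, and hence $\eps_r/R_r\to0$. The second part of Lemma \ref{bad} then gives $R_r^b\lesssim L^a$.
\end{proof}

\begin{lem}\label{step}
There is $\Lambda_*$ with the following property. If $r<r'$ are consecutive returns, $r$ is large, and $\Lambda_r\ge\Lambda_*$, then
\begin{equation}\label{two}
\Lambda_{r'}\ge b\Lambda_r-C\qquad\text{and}\qquad R_r^b\lesssim R_{r'}^a .
\end{equation}
\end{lem}

\begin{proof}
The number $j=r'-r$ is the least positive integer with $-\theta_r<\br j<0$. By (R2), $j=v+iu$ with $1\le i\le m$, at some high level $(v,u,w)$. Also $\theta_r<|\br{j-u}|$.

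\smallskip\noindent\emph{Step 1: the side arcs.}
We choose an arc $B$ adjacent to $J_r$ on the right, of rotation length at most $2\br u$, and a number $L>0$, such that
\begin{equation}\label{side}
|f^jB|\gtrsim|J_{r'}|,\qquad R_r^b\lesssim L^a .
\end{equation}

Suppose $j=w$. Let $B$ end at the right end of $J_{r-w}$. Then $f^jB\supset J_r$, and $|J_r|\ge\eps_r>R_{r'}$. Let $r_0$ be the last return before time $w$. As $r'\ge w$, we have $r_0\le r$. Hence $R_{r_0}\ge R_r$ and $\theta_{r_0}>|\br w|$. Take $L$ from Lemma \ref{short} with $t=w-u$. The rotation length of $[-L,0]$ is at most $|\br{w-u}|-\theta_{r_0}<\br u$. So, by (R1), no point $x_{-n}$ with $0<n<j$ lies in $(-L,0)$.

Suppose $j<w$. Then $\theta_r>|\br j|>\br u$. It follows that $r<u$, since otherwise $\theta_{r-u}$ would lie in $(0,\theta_r)$. Therefore $u+v\le r'<w$. Since $\theta_{r'}<\br u$, (R1) shows that the return after $r'$ comes no earlier than $w$. Thus $r$ is the last return before $u+v$, and $r'$ is the last return before $w$.

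In this case let $B$ end at the right end of $J_{r+2u}$. Lemma \ref{short} with $t=w-u$ gives the first inequality in (\ref{side}). Take $L$ from the same lemma with $t=v$. By (R1), if $0<n<j$ and $x_{-n}\in(-L,0)$, then $n$ is a multiple of $u$ and $\br n=(n/u)\br u$.

In both cases, by (R1), at most three of the arcs $f^nB$, $0\le n<j$, contain $0$.

\smallskip\noindent\emph{Step 2: the first inequality.}
Let $A=[0,\eps_r)$ and $\mathcal T=A\cup J_r\cup B$. By the minimality of $j$, the arcs $f^nA$, $0<n<j$, do not contain $0$. The left term of $H(f\mathcal T)$ is at least $b\Lambda_r-C$. So $(*)$ gives
\begin{equation}\label{big}
H(f^n\mathcal T)\ge b\Lambda_r-C\qquad(1\le n\le j).
\end{equation}
For $n=j$, the right term is bounded by (\ref{side}). The left term is at most $\Lambda_{r'}$, because $f^jA\supset[0,\eps_{r'})$. This proves the first inequality in (\ref{two}).

\smallskip\noindent\emph{Step 3: the second inequality.}
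If $R_{r'}\ge L$, it follows from (\ref{side}). Assume $R_{r'}<L$. Let
$$A^*=[-R_{r'},\eps_r),\qquad\mathcal T^*=A^*\cup J_r\cup B .$$
Since $f^j$ moves points to the left, $f^jA^*\supset[-R_{r'},0]$. Together with (\ref{side}), this gives $H(f^j\mathcal T^*)\le C$.

Let $n_0$ be the last time in $[0,j)$ at which $0$ lies inside $f^{n_0}A^*$. By Step 1, $n_0=0$ if $j=w$, and $n_0$ is a multiple of $u$ if $j<w$. By $(*)$, $H(f^{n_0+1}\mathcal T^*)\le C$. Since $f^{n_0}$ does not move points to the left, we have $f^{n_0}A^*=[-y,\eps_{r+n_0})$ with $0<y\le R_{r'}$. We claim that
\begin{equation}\label{claim}
\eps_{r+n_0}\lesssim e^{-\Lambda_r}R_{r+n_0}.
\end{equation}
Granting this, for large $\Lambda_*$ Lemma \ref{bad} gives
$$R_r^b\le R_{r+n_0}^b\lesssim y^a\le R_{r'}^a,$$
as required.

For $n_0=0$ the claim is the definition of $\Lambda_r$. Let $n_0>0$, so that $j<w$ and $\theta_r>\br u$. The intervals $J_r,J_{r+u},\dots,J_{r+n_0}$ lie in this order to the right of $0$. For $n=u,2u,\dots,n_0$ we have
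$$f^nA\supset[\eps_{r+n-u},\eps_{r+n})\supset J_{r+n-u},\qquad f^nB\supset J_{r+n+u}.$$
The right term of $H(f^{n_0}\mathcal T)$ is bounded, by Lemma \ref{bad} applied to $f^{n_0}\mathcal T^*$.

Whenever the right term of $H(f^n\mathcal T)$ is bounded, (\ref{big}) gives
\begin{equation}\label{gap}
\eps_{r+n}-\eps_{r+n-u}\le|f^nA|\lesssim e^{-b\Lambda_r}|J_{r+n}|.
\end{equation}
For large $\Lambda_*$ this implies $|J_{r+n-u}|\le|J_{r+n}|$, so the right term at time $n-u$ is at most $\log2$. By downward induction, (\ref{gap}) holds for all $n=u,\dots,n_0$, with a uniform constant. The intervals $J_{r+n}$ are disjoint and lie in $[0,R_{r+n_0}]$. Summing (\ref{gap}), we obtain
$$\eps_{r+n_0}\le\eps_r+Ce^{-b\Lambda_r}R_{r+n_0},$$
which gives (\ref{claim}).
\end{proof}

\section{Conclusions}

\noindent\emph{Proof of Theorem A.}
The map $f(x)=x^2$ is convex with orders $(1,2)$, and $\tau=0$ is parabolic. Here $O=\Z$ and $T(x)=\log(1/x)$. So $|s([c,d])|=\log(\log c/\log d)$, which is less than $\log2$ exactly when $c>d^2$. Apply Theorem \ref{tower}. \qed

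\medskip\noindent\emph{Proof of Theorem B.}
An open interval around an irrational parameter contains a parabolic parameter, because $\rho$ is monotone, continuous and not constant on it. At that parameter, every short enough compact interval around a point off $O$ is thin. The first assertion follows from Theorem \ref{tower}.

Let $a=1$, and let $\mathcal K$ be the closure of the set of irrational parameters. It has no isolated points, and only countably many of its points have rational rotation numbers. By Lemma \ref{semi}, it contains all parabolic parameters.

For an open arc $V$, the set of parameters for which the forward orbit of $0$ enters $V$ is open. Its intersection with $\mathcal K$ is dense in $\mathcal K$. Indeed, parabolic parameters are dense in $\mathcal K$, and at each of them Lemma \ref{next} provides a limit orbit meeting $V$. Then $\hat O$ meets $V$ for all large $N$ in the corresponding sequence.

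By Baire's theorem, the orbit of $0$ is dense for a residual set of irrational parameters. A circle homeomorphism with a dense orbit and no periodic points is conjugate to a rotation. \qed

\medskip\noindent\emph{Proof of Theorem C.}
After a reflection we may assume $a\le b$. Suppose that the semiconjugacy $\pi$ is not injective.

Assume first that $\pi^{-1}(0)$ is a nondegenerate interval. We may change $f$ inside it without changing $\pi$. If $0$ is an interior point, we can make $f$ a $C^2$ diffeomorphism. If $0$ is an endpoint, we can give $f$ the form $f(0)+\operatorname{sign}(\psi)|\psi|^\ell$ near $0$, with $\ell\in\{a,b\}$ and $\psi$ a $C^2$ diffeomorphism. By the theorems of Denjoy and Yoccoz (see \cite[Ch.~I and IV]{MvS}), a circle homeomorphism of either kind without periodic points has no wandering intervals. This is a contradiction.

So we are in the setting of \S5. By Lemma \ref{short}, there is a return $r_0$, as late as we like, with $\Lambda_{r_0}$ as large as we like. Let $r_0<r_1<\cdots$ be the subsequent returns. By induction, Lemma \ref{step} applies to all of them, and gives
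$$\Lambda_{r_n}\ge b^n,\qquad\log\frac1{R_{r_n}}\le C(n+1)\Big(\frac ba\Big)^n .$$
On the other hand, $J_{r_{n+1}}$ lies between $0$ and $J_{r_n}$, so
$$\Lambda_{r_n}\le\log\frac1{\eps_{r_n}}\le\log\frac1{R_{r_{n+1}}} .$$
Since $a>1$, these inequalities are incompatible for large $n$. \qed

\medskip\noindent\emph{Proof of Theorem D.}
For $a>1$, apply Theorem C. For $a=1$, apply Theorem B to $f(x)=x^b$. \qed

\end{document}
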